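\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^9}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title[The Gelfand problem in dimension ten]{Singular extremal solutions of the Gelfand problem: The borderline dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brezis and V\'azquez asked whether the extremal solution of $-\Delta u=\lambda e^u$, which is unbounded on the ball of $\R^n$ for $n\geq 10$, remains unbounded on other convex domains. D\'avila and Dupaigne proved that it does on small smooth deformations of the ball when $n\geq 11$. We settle the case $n=10$, in which the linearized operator has a Hardy potential with the critical constant. The extremal solution is unbounded whenever the domain contains a ball of almost full volume, and it is bounded on every sufficiently eccentric convex domain. On an arbitrary analytic domain of $\R^{10}$, a singularity survives all small perturbations if and only if the bottom of the spectrum of the linearized operator is positive. Both alternatives occur among ellipsoids. The main point is that every bubble has a positive mass, which removes the logarithmic term from the limit of the first eigenfunctions.
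\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a smooth bounded domain $\Omega\subset\R^n$ and $\lambda>0$, the Gelfand problem is
\begin{equation}\label{G}
\left\{\begin{array}{rl}
-\Delta u=\lambda e^u&\hbox{in }\Omega,\\
u=0&\hbox{on }\partial\Omega.
\end{array}\right.
\end{equation}
To a solution $u\in H^1_0(\Omega)$ we associate
$$Q_u(f):=\int_\Omega\left(|\nabla f|^2-\lambda e^uf^2\right)dx,\qquad \mu(u):=\inf\left\{Q_u(f);\ f\in C_c^\infty(\Omega),\ \|f\|_2=1\right\},$$
and we call $u$ {\it stable} if $\mu(u)\geq0$. There is a threshold $\lambda^*=\lambda^*(\Omega)$ below which \eqref{G} has a classical minimal solution $u_\lambda$, and above which it has no solution. As $\lambda\uparrow\lambda^*$, the $u_\lambda$ increase to a stable solution $u^*=u^*_\Omega\in H^1_0(\Omega)$, the {\it extremal solution}. We write $\mu(\Omega):=\mu(u^*_\Omega)$.

The extremal solution is bounded if $n\leq 9$. This is due to Crandall--Rabinowitz \cite{CR}, and was extended to general nonlinearities by Cabr\'e--Figalli--Ros-Oton--Serra \cite{CFRS}. On the unit ball and for $n\geq10$, one has $u^*=-2\log|x|$ and $\lambda^*=2(n-2)$, see Joseph--Lundgren \cite{JL}. Brezis--V\'azquez \cite{BV} asked whether $u^*$ is unbounded on convex domains when $n\geq10$. The question reappears in Open Problem 6.1 of Brezis \cite{B}.

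D\'avila--Dupaigne \cite{DD} showed that the answer depends on the domain. On the one hand, $u^*$ is bounded on certain thin domains (see also Dancer \cite{Da}). On the other hand, they constructed singular solutions on small smooth deformations of the ball, and identified them with $u^*$ when $n\geq11$. The recent papers \cite{YZ,S,WWWY} produce unbounded extremal solutions on convex domains, the last two in all dimensions $n\geq 10$, but they do so by adapting the nonlinearity. For the exponential, it has to our knowledge remained open whether the singularity survives a perturbation of the ball of $\R^{10}$.

The difficulty can be read on the linearized operator $-\Delta-2(n-2)|x|^{-2}$. For $n\geq11$, the coefficient $2(n-2)$ is less than the Hardy constant $\frac{(n-2)^2}{4}$, and a small relative change of the potential does no harm. For $n=10$ both numbers are equal to $16$, and there is no margin. {\it From now on, $n=10$.} Our first two results describe the round and the eccentric domains.

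\begin{theorem}\label{th:round}{\rm\bf (Nearly round domains)}
There exists $\delta>0$ such that the following holds. If a smooth bounded domain $\Omega\subset\R^{10}$ contains a ball $B$ with $|\Omega\setminus B|\leq\delta|B|$, then $u^*_\Omega$ is unbounded. It has exactly one singular point $y$, and
\begin{equation}\label{asymp}
u^*_\Omega(x)=\log\frac{16}{\lambda^*|x-y|^2}+O\left(|x-y|^{1/3}\right)\quad\hbox{as }x\to y.
\end{equation}
\end{theorem}

\begin{theorem}\label{th:convex}{\rm\bf (Convex domains)}
There exists $K>0$ such that, for every smooth bounded convex domain $\Omega\subset\R^{10}$,
\begin{enumerate}[i)]
\item $u^*_\Omega$ is bounded if the diameter of $\Omega$ is at least $K$ times its inradius;
\item $u^*_\Omega$ has at most $K$ singular points.
\end{enumerate}
\end{theorem}

Theorem \ref{th:round} puts no condition on the topology, the diameter or the curvature of $\Omega$. It is a consequence of a criterion which applies to any domain. We write $\Omega_j\to\Omega$ if the $\Omega_j$ are smooth bounded domains, $|\Omega_j\setminus\Omega|\to0$, and each compact subset of $\Omega$ lies in $\Omega_j$ for $j$ large.

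\begin{theorem}\label{th:crit}{\rm\bf (Persistence of singularities)}
Let $\Omega\subset\R^{10}$ be a smooth bounded domain.
\begin{enumerate}[i)]
\item If $\Omega_j\to\Omega$, then $\lambda^*(\Omega_j)\to\lambda^*(\Omega)$ and $\mu(\Omega_j)\to\mu(\Omega)$. For $j$ large, the number of singular points of $u^*_{\Omega_j}$ is at most that of $u^*_\Omega$, which is finite.
\item If $\mu(\Omega)>0$ and $\Omega_j\to\Omega$, then $u^*_{\Omega_j}$ is unbounded for $j$ large.
\item If $\mu(\Omega)=0$ and $\partial\Omega$ is analytic, then $\Omega$ is a $C^\infty$ limit of analytic domains whose extremal solutions are bounded.
\item If $u^*_\Omega$ is unbounded, then $\Omega$ is a $C^\infty$ limit of analytic domains with $\mu>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}[i)]
\item There is an ellipsoid $E\subset\R^{10}$ such that $u^*_E$ is unbounded and $\mu(E)=0$. Its singularity is removed by arbitrarily small analytic deformations of $E$.
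\item For each $k\geq1$, there is a smooth bounded domain of $\R^{10}$, diffeomorphic to a ball, whose extremal solution has exactly $k$ singular points.
\end{enumerate}
\end{corollary}

The constants $\delta$ and $K$ come from compactness arguments and are not explicit. We do not decide whether a convex domain can carry two singular points. Wang--Wei--Wu--Yang \cite{WWWY} showed that it can if $e^u$ is modified on a bounded range of values.

Let us explain the proof of the continuity of $\mu$. If classical stable solutions converge to a singular one, their first eigenfunctions have, after normalization, a positive limit $\phi$. This fact alone does not identify the limiting eigenvalue, since there are positive weak eigenfunctions for every eigenvalue in $[0,\mu(\Omega)]$, see Cabr\'e--Martel \cite{CM}. Near a singular point, $\phi$ behaves like
$$r^{-4}\left(c_1\log\frac1r+c_2\right),$$
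and what has to be shown is that $c_1=0$. The idea of using sharp pointwise estimates along a blow-up to force such a coefficient to vanish is that of Druet \cite{Dr} for the Brezis--Nirenberg problem, and of Ghoussoub--Robert \cite{GR} for Hardy potentials below the critical constant. In our setting the two indicial roots coincide, and $c_1=0$ will follow from the sign of a coefficient at infinity of the bubble, which we call its {\it mass}.

Section \ref{sec:est} contains the a priori estimates, Section \ref{sec:mass} the definition and the positivity of the mass, and Section \ref{sec:blow} the blow-up analysis. The theorems are proved in Sections \ref{sec:proof} and \ref{sec:convex}. An appendix gathers three standard facts on equations in cylinders.

\section{Estimates for stable solutions in dimension ten}\label{sec:est}

We shall use the following known results, for which we refer to \cite{BCMR,BV,CR} and to the book \cite{Du}.
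\begin{enumerate}[(F1)]
\item For each $\lambda$, problem \eqref{G} has at most one stable solution in $H^1_0(\Omega)$. If it has a nonnegative weak supersolution, then $\lambda\leq\lambda^*$. In particular, an unbounded stable solution in $H^1_0(\Omega)$ is the extremal solution.
\item For $\lambda<\lambda^*$ one has $\mu(u_\lambda)>0$, and $\mu(u_\lambda)\downarrow\mu(\Omega)$ as $\lambda\uparrow\lambda^*$. If $u^*$ is bounded, then $\mu(\Omega)=0$.
\item If $B$ is a ball of $\R^{10}$, then $\mu(B)>0$. This is the improved Hardy inequality of \cite{BV}.
\item $\lambda^*(\Omega)$ is bounded from above in terms of the inradius of $\Omega$. It is bounded from below in terms of the maximum of the torsion function, hence in terms of either the volume or the width of $\Omega$.
\end{enumerate}

In this section, $u$ is a classical stable solution of \eqref{G} on a smooth bounded domain $\Omega\subset\R^{10}$, and no constant depends on $u$, $\lambda$ or $\Omega$. We extend $u$ by zero and set
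$$U:=u+\log\lambda .$$
Then $-\Delta U=e^U$ in $\Omega$, and $-\Delta U\leq e^U$ in $\R^{10}$ in the sense of distributions. The class of these functions is invariant under $U\mapsto U(y+r\,\cdot)+2\log r$, which replaces $\lambda$ by $\lambda r^2$. We start with the estimate of Crandall--Rabinowitz \cite{CR}, localized as in Farina \cite{F}.

\begin{lemma}\label{lem:L3}
We have $\int_\Omega e^{3u}\,dx\leq C|\Omega|$. Moreover, if $y\in\R^{10}$ and $\lambda r^2\leq1$, then
$$\int_{B_r(y)}\left(e^{3U}+|\nabla e^U|^2\right)dx\leq Cr^4 .$$
\end{lemma}

\begin{proof}
Let $f$ be smooth. Testing the equation with $\frac12(e^{2u}-1)f^2$ and the stability with $(e^u-1)f$, we get
\begin{align}
\int e^{2u}|\nabla u|^2f^2&=\frac\lambda2\int e^u(e^{2u}-1)f^2+\frac14\int(e^{2u}-1-2u)\Delta (f^2),\label{grad}\\
\lambda\int e^u(e^u-1)^2f^2&\leq\int e^{2u}|\nabla u|^2f^2-\int(e^u-1)^2f\Delta f .\nonumber
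\end{align}
Hence
$$\lambda\int e^u(e^u-1)(e^u-3)f^2\leq C\int e^{2u}\left(|\nabla f|^2+|f\Delta f|\right).$$
The choice $f=1$ gives the first assertion. Now take $f=\zeta^3$, where $\zeta$ is a cut-off function between $B_r(y)$ and $B_{2r}(y)$. Since $\lambda\leq r^{-2}$, we obtain $\int e^{3U}\zeta^6\leq Cr^{-2}\int e^{2U}\zeta^4$. H\"older's inequality and \eqref{grad} conclude the proof.
\end{proof}

Given a center $y\in\R^{10}$, we write $x=y+e^t\theta$ with $(t,\theta)\in\R\times\Sp$, and we define
\begin{equation}\label{def:v}
v:=U+2t-\log16,\qquad W:=e^{v/2}=\tfrac14|x-y|\,e^{U/2}.
\end{equation}
Integrals and gradients of $v$ and $W$ are taken on the cylinder $\R\times\Sp$, the sphere having total measure one. A bar denotes the mean over $\Sp$. The function $\log(16|x-y|^{-2})$ corresponds to $v=0$, $W=1$. In $\Omega$ the equation reads
\begin{equation}\label{eq:v}
v_{tt}+8v_t+\Delta_{\Sp}v+16v=-16\,(e^v-1-v).
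\end{equation}
By Lemma \ref{lem:L3},
\begin{equation}\label{W6}
\int_{(t-1,t)\times\Sp}W^6\leq C\quad\hbox{whenever }\lambda e^{2t}\leq1 .
\end{equation}
The next lemma is the place where the dimension is used.

\begin{lemma}\label{lem:key}
Let $\eta=\eta(t)$ be smooth, constant near $-\infty$ and zero for $t\geq t_1$. Assume that $\sigma:=\sqrt\lambda\,e^{t_1}\leq1$, and put $\chi:=\eta^2$. Then
\begin{align}
\int\chi\left(4|\nabla W|^2+16W^2-16W^4\right)&=\int W^2(\chi''-8\chi')+O(\sigma),\label{I}\\
3\int\chi|\nabla W|^2&\leq\int W^2(\chi''-8\chi'-\eta\eta'')+O(\sigma),\label{K}
\end{align}
where the implied constants depend only on $\|\eta\|_{C^2}$.
\end{lemma}

\begin{proof}
Since $W$ and $\nabla W$ are $O(e^t)$ as $t\to-\infty$, we may assume that $\eta$ has compact support. Put $r=e^t$ and $g=r^{-6}\chi$. Testing the equation with $(e^U-\lambda)g$ gives
$$\int_{\R^{10}}\left(4|\nabla e^{U/2}|^2g-(e^U-\lambda-\lambda u)\Delta g\right)dx=\int_{\R^{10}}e^U(e^U-\lambda)g\,dx .$$
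We have $e^{U/2}=4W/r$ and $\Delta g=r^{-8}(\chi''-4\chi'-12\chi)$. Moreover $\lambda(1+u)r^2\leq8\sqrt\lambda\,rW$ and $\lambda e^Ur^4=16\lambda r^2W^2$, so the terms containing $\lambda$ contribute $O(\sigma)$ by \eqref{W6}. After division by $16$, we find
$$4\int\chi\left((W_t-W)^2+|\nabla_{\Sp}W|^2\right)+\int W^2(12\chi+4\chi'-\chi'')=16\int\chi W^4+O(\sigma).$$
An integration by parts turns this into \eqref{I}.

For a test function $r^{-4}f$, stability means that $16\int(W^2-1)f^2\leq\int|\nabla f|^2$. The function $f=\eta\,(W-\sqrt\lambda\,r/4)$ vanishes outside $\Omega$, and is therefore admissible. We integrate the cross term by parts and use \eqref{W6} again, which yields
$$\int\chi\left(16W^4-16W^2-|\nabla W|^2\right)\leq-\int W^2\eta\eta''+O(\sigma).$$
Adding this to \eqref{I} proves \eqref{K}.
\end{proof}

In particular, \eqref{W6} and \eqref{K} give, for every center $y$,
\begin{equation}\label{finite}
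\int_{(-\infty,t_1-1)\times\Sp}|\nabla W|^2\leq C\quad\hbox{whenever }\lambda e^{2t_1}\leq1 .
\end{equation}
An interior $\eps$-regularity theorem for stable solutions is due to Wang \cite{W}. We need a version that does not see the boundary, and it follows from Lemma \ref{lem:key}.

\begin{lemma}\label{lem:eps}
There exists $\eps_0>0$ such that, if $r^{-8}\int_{B_r(x_0)}e^U\,dx\leq\eps_0$ for some $x_0\in\R^{10}$ and $r>0$, then $e^U\leq Cr^{-2}$ in $B_{r/4}(x_0)$.
\end{lemma}

\begin{proof}
We may take $x_0=0$ and $r=1$. As $e^U\geq\lambda$, we have $\lambda\leq C\eps_0$. For a center $y\in B_{1/2}$, put $m(t):=\int_{(t-1,t)\times\Sp}W^2$. Then $m(-2)\leq C\eps_0$, and \eqref{K} gives $\int_{\{t<-2\}}|\nabla W|^2\leq C\sqrt{\eps_0}$.

Fix $\kappa\in(0,1)$. We claim that if $\eps_0$ is small enough, then $m(t)<\kappa$ for all $t\leq-2$. Otherwise, along a sequence with $\eps_0\to0$, there are points $t_j\leq-2$ at which $m=\kappa$. On $(t_j-1,t_j)\times\Sp$, the function $W$ then tends to the constant $\sqrt\kapp$ in $L^2$ by Poincar\'e's inequality, and in $L^4$ by \eqref{W6}. Identity \eqref{I}, with $\eta$ supported in this interval, gives $\kappa=\kappa^2$. This proves the claim. Summing over annuli, we get
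\begin{equation}\label{morrey}
s^{-8}\int_{B_s(y)}e^U\,dx\leq C\kappa\quad\hbox{for all }y\in B_{1/2}\hbox{ and }s\leq e^{-2}.
\end{equation}

Let $y$ maximize $(\frac12-|y|)^2e^{U(y)}$ in $B_{1/2}$. Suppose that the maximum is larger than $100$, and put $s:=e^{-U(y)/2}$. Then $s\leq e^{-2}$ and $-\Delta U\leq e^U\leq4s^{-2}$ in $B_s(y)$, so the mean of $U$ over $B_s(y)$ is at least $U(y)-1$. By Jensen's inequality, the left-hand side of \eqref{morrey} is at least $|B_1|/e$. This is impossible if $\kappa$ has been chosen small.
\end{proof}

\begin{lemma}\label{lem:const}
For all $c_0,\eps>0$ there exists $\delta>0$ with the following property. Assume that the annulus $\{|t-t_0|<2\}$ lies in $\Omega$, that $\lambda e^{2t_0}\leq\delta$, and that $\|W-c\|_{L^2}\leq\delta$ on this annulus for some constant $c\geq c_0$. Then $|v|\leq\eps$ on $\{|t-t_0|\leq1\}$.
\end{lemma}

\begin{proof}
Rescale to $t_0=0$ and consider a sequence with $\delta\to0$. By \eqref{W6}, we may assume that $W$ converges in $L^2$ to a constant $c\geq c_0$. Lemma \ref{lem:eps}, applied on small balls, bounds $U$ locally from above. By Harnack's inequality and elliptic estimates, $v\to2\log c$ in $C^2_{loc}$. Equation \eqref{eq:v} forces $c=1$.
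\end{proof}

\section{The mass of a bubble}\label{sec:mass}

We call {\it bubble} a smooth solution of $-\Delta U=e^U$ in $\R^{10}$ such that $U(x)+2\log|x|\to\log16$ as $|x|\to\infty$.

\begin{proposition}\label{prop:mass}
Let $U$ be a bubble. There is a center $y$ for which $v=O(e^{-3.9t})$ as $t\to+\infty$. With this center, the following hold.
\begin{enumerate}[i)]
\item We have $\bar v(t)=-(Mt+O(1))e^{-4t}$ as $t\to+\infty$, where
$$M:=16\int_{\R\times\Sp}e^{4t}(e^v-1-v)\in(0,\infty).$$
We call $M$ the {\rm mass} of the bubble.
\item If $\phi>0$ solves $-\Delta\phi=e^U\phi$ in $\R^{10}$ and $\psi:=e^{4t}\phi$, then $t\,\bar\psi'(t)/\bar\psi(t)\to1$ as $t\to+\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
On spherical harmonics of degree $\ell$, the characteristic exponents of the left-hand side of \eqref{eq:v} are
\begin{equation}\label{roots}
-4\pm\sqrt{\ell(\ell+8)}.
\end{equation}
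The only one in $(-4,\frac25]$ is $-1$, which corresponds to $\ell=1$.

Take first the origin as center. By (A1) of the appendix, $v=O(e^{-t/3})$. The right-hand side of \eqref{eq:v} is $O(v^2)$, so two applications of (A2) give
$$v=2e^{-t}\,y\cdot\theta+O(e^{-1.1t})$$
for some $y\in\R^{10}$. With $y$ as the new center, the first term disappears. Two further applications of (A2) give $v=O(e^{-3.9t})$, and the same bound holds for the derivatives of $v$.

Set $Y:=-e^{4t}\bar v$. Averaging \eqref{eq:v} gives $Y''=16e^{4t}\,\overline{e^v-1-v}$. This function is nonnegative, is not identically zero, and decays exponentially at both ends. Since $Y'\to0$ at $-\infty$, we get $Y'\to M$ at $+\infty$, and (i) follows.

We turn to (ii). The function $\psi$ solves
\begin{equation}\label{eq:psi}
\psi_{tt}+\Delta_{\Sp}\psi+16(e^v-1)\psi=0 .
\end{equation}
As $\psi>0$, we have $|\bar\psi''|\leq Ce^{-3t}\bar\psi$ for $t\geq0$. By (A3), $\bar\psi=c_1t+c_2+o(1)$ and $\bar\psi'\to c_1$, with $(c_1,c_2)\neq(0,0)$. It is enough to prove that $c_1\neq0$.

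Suppose that $c_1=0$. Then $\psi$ is bounded by Harnack's inequality, and (A2) gives $\psi=c_2+O(e^{-2t})$ and $\psi_t=O(e^{-2t})$. The function
$$\omega:=e^{4t}v_t=e^{4t}\left((x-y)\cdot\nabla U+2\right)$$
is another solution of \eqref{eq:psi}. Hence the mean of $\psi\omega_t-\omega\psi_t$ is independent of $t$, and it is zero, as one sees by letting $t\to-\infty$. Since $\omega$ and $\omega_t$ are $O(e^{0.1t})$, it follows that $c_2\bar\omega'\to0$ at $+\infty$. But $\bar\omega=4Y-Y'$, so that $\bar\omega'\to4M>0$. This contradicts $c_2\neq0$.
\end{proof}

\section{Blow-up analysis}\label{sec:blow}

In this section $\Omega$ is a bounded Lipschitz open set, $\Omega_j\to\Omega$, and $u_j$ is a classical stable solution of \eqref{G} on $\Omega_j$ with parameter $\lambda_j\to\lambda>0$. We pass to subsequences freely. By Lemma \ref{lem:L3}, $u_j\to u$ weakly in $H^1(\R^{10})$ and $e^{u_j}\to e^u$ in $L^2_{loc}$. The limit vanishes a.e.\ outside $\Omega$, so it is a stable solution of \eqref{G} in $H^1_0(\Omega)$. With $U=u+\log\lambda$, we define the compact set
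$$\Sigma:=\Big\{y\in\R^{10};\ r^{-8}\int_{B_r(y)}e^U\,dx\geq\eps_0\hbox{ for all }r>0\Big\}\subset\overline\Omega .$$

\begin{proposition}\label{prop:blow}
The set $\Sigma$ is a finite subset of $\Omega$, and $(u_j)$ is uniformly bounded outside any neighborhood of $\Sigma$. For each $y\in\Sigma$, the following hold.
\begin{enumerate}[i)]
\item $U(x)=\log(16|x-y|^{-2})+O(|x-y|^{1/3})$ as $x\to y$.
\item There are $y_j\to y$ and $\tau_j\to-\infty$ such that $U_j(y_j+e^{\tau_j}\,\cdot)+2\tau_j$ converges in $C^2_{loc}$ to a bubble whose center, in the sense of Proposition \ref{prop:mass}, is the origin.
\item There are $C,R_0>0$ such that, with center $y_j$ and for $j$ large,
\begin{equation}\label{neck}
|v_j|\leq C\left(e^{-(t-\tau_j)/3}+e^{t/3}\right)\quad\hbox{for }\tau_j+R_0\leq t\leq-R_0 .
\end{equation}
In particular, $e^{U_j}\leq C|x-y_j|^{-2}$ in a fixed neighborhood of $y$.
\end{enumerate}
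\end{proposition}

\begin{proof}
{\bf Step 1: The regular set.} By Lemma \ref{lem:eps}, $(u_j)$ is bounded near any point outside $\Sigma$. If a ball $B_r$ does not meet $\Omega$, then Lemma \ref{lem:L3} and H\"older's inequality give
$$\int_{B_r}e^{U_j}\,dx\leq\lambda_j|B_r|+C|\Omega_j\setminus\Omega|^{2/3}.$$
Taking $r$ small and fixed, we see that the bound is uniform at infinity.

\smallskip
{\bf Step 2: The singular points.} Take $y\in\Sigma$ as center. The bounds \eqref{W6} and \eqref{finite} pass to the limit. Hence, if $t_k\to-\infty$, a subsequence of $W(t_k+\cdot\,,\cdot)$ converges in $L^2_{loc}$ to a constant $c$. Moreover,
\begin{equation}\label{density}
\eps_0\leq e^{-8t_k}\int_{B_{e^{t_k}}(y)}e^U\,dx=16|\Sp|\int_{-\infty}^0e^{8s}\,\overline{W^2}(t_k+s)\,ds\to2|\Sp|c^2 .
\end{equation}
Thus $c\geq c_0>0$. If $y$ were on $\partial\Omega$, we would have $W=\sqrt\lambda\,e^t/4$ in an exterior cone, and so $c=0$. Therefore $y\in\Omega$.

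Given $\eps>0$ and $t_0$ sufficiently negative, Lemma \ref{lem:const} now applies to $u_j$ for $j$ large. It shows that $y$ is isolated in $\Sigma$ and that $v\to0$ uniformly as $t\to-\infty$. So $\Sigma$ is finite, and (i) follows from (A1).

\smallskip
{\bf Step 3: The bubble.} Let $x_j$ be a maximum point of $U_j$ in a small closed ball around $y$, and put $\tau_j:=-U_j(x_j)/2$. Then $x_j\to y$ and $\tau_j\to-\infty$. The functions $U_j(x_j+e^{\tau_j}\cdot)+2\tau_j$ vanish at the origin and are nonpositive on larger and larger balls. They therefore converge in $C^2_{loc}$ to an entire solution $\tilde U$.

By \eqref{finite}, we have $\int_{\R\times\Sp}|\nabla\tilde W|^2<\infty$. Since $\tilde U(0)=0$, Lemma \ref{lem:eps} gives $R^{-8}\int_{B_R}e^{\tilde U}\geq\eps_0$ for all large $R$. The argument of Step 2, now with $t_k\to+\infty$ in \eqref{density}, shows that $\tilde U$ is a bubble. If $b$ is its center, then (ii) holds with $y_j:=x_j+e^{\tau_j}b$.

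\smallskip
{\bf Step 4: The neck.} Take $y_j$ as center and let $1<L<R$. Choose $\eta$ equal to $1$ on $[\tau_j+R,-R]$ and supported in $[\tau_j+R-L,-R+L]$, with $|\eta'|\leq C/L$ and $|\eta''|\leq C/L^2$. By (i) and (ii), $W_j$ tends to $1$ uniformly on the support of $\eta'$, when first $j\to\infty$ and then $R\to\infty$. Since $\int(\chi''-8\chi'-\eta\eta'')\,dt=\int\eta'^2\,dt$, inequality \eqref{K} gives
$$\limsup_{R\to\infty}\ \limsup_{j\to\infty}\int_{(\tau_j+R,-R)\times\Sp}|\nabla W_j|^2\leq\frac CL .$$
As $L$ is arbitrary, the left-hand side is zero.

Let $\eps_1\leq1$ be the constant in (A1), and take $R$ and then $j$ large. Let $t_0\in[\tau_j+R+2,-R-2]$, and suppose that $|v_j|\leq\eps_1$ on $[t_0-1,t_0]$. By Poincar\'e's inequality, $W_j$ is then close in $L^2(\{|t-t_0|<2\})$ to a constant $c\geq1/2$. By Lemma \ref{lem:const}, $|v_j|\leq\eps_1$ on $[t_0,t_0+1]$. The assumption holds for $t_0=\tau_j+R+2$ by (ii). Hence $|v_j|\leq\eps_1$ on $[\tau_j+R+2,-R-2]$, and (A1) gives \eqref{neck}.
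\end{proof}

We now use the positivity of the mass.

\begin{proposition}\label{prop:eig}
We have $\mu(u_j)\to\mu(u)$. Moreover, there is a function $\phi\geq0$ with $\|\phi\|_2=1$, of class $H^1$ away from $\Sigma$ and vanishing outside $\Omega$, such that
\begin{equation}\label{ground}
-\Delta\phi-e^U\phi=\mu(u)\phi\ \hbox{ in }\Omega\setminus\Sigma,\qquad\phi(x)\leq C|x-y|^{-4}\ \hbox{ near each }y\in\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
Using fixed test functions, we see that $\mu_j:=\mu(u_j)$ satisfies $\limsup\mu_j\leq\mu(u)$. We may assume that $\mu_j\to\mu_\infty$. Let $\phi_j>0$ be the first eigenfunction on $\Omega_j$, with $\|\phi_j\|_2=1$.

Fix $y\in\Sigma$ and take $y_j$ as center. The function $\psi_j:=e^{4t}\phi_j$ solves \eqref{eq:psi} with the additional term $\mu_je^{2t}\psi_j$. By \eqref{neck}, the function $h_j:=\bar\psi_j'/\bar\psi_j$ satisfies
$$h_j'+h_j^2\geq-C_0E\quad\hbox{on }[\tau_j+R_0,-R_0],\qquad\hbox{where }E:=e^{-(t-\tau_j)/3}+e^{t/3}.$$
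We compare it with $\underline h:=6C_0\left(e^{-(t-\tau_j)/3}-e^{t/3}\right)$. If $R\geq R_0$ is large, then
$$\underline h'+\underline h^2\leq-2C_0E+36C_0^2E^2<-C_0E\quad\hbox{on }[\tau_j+R,-R].$$
By Harnack's inequality, $\phi_j(y_j+e^{\tau_j}\cdot)/\phi_j(y_j)$ converges in $C^1_{loc}$ to a positive solution of the linearized equation of the bubble. By Proposition \ref{prop:mass}(ii), we can fix $R$ so large that, for all large $j$,
$$h_j(\tau_j+R)\geq\frac1{2R}>6C_0e^{-R/3}\geq\underline h(\tau_j+R).$$
It follows that $h_j\geq\underline h\geq-6C_0e^{t/3}$ on $[\tau_j+R,-R]$. By integration, $\bar\psi_j(t)\leq C\bar\psi_j(-R)\leq C$ on this interval. Harnack's inequality, on the neck and at the scale of the bubble, then gives
\begin{equation}\label{phibound}
\phi_j(x)\leq C|x-y_j|^{-4}\quad\hbox{in a fixed neighborhood of }y .
\end{equation}

Away from $\Sigma$ the potentials $e^{U_j}$ are uniformly bounded, so $(\phi_j)$ is bounded there in $H^1$, and thus in $L^{5/2}$. We also know that $|\Omega_j\setminus\Omega|\to0$ and that $|x|^{-8}$ is locally integrable. Therefore $\phi_j$ converges in $L^2(\R^{10})$ to a function $\phi$ of norm one. This function has all the stated properties, with $\mu_\infty$ in place of $\mu(u)$.

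Let $\eta_k$ be equal to $0$ where $\dist(x,\Sigma)\leq e^{-2k}$, to $1$ where $\dist(x,\Sigma)\geq e^{-k}$, and affine in $\log\dist(x,\Sigma)$ in between. Then $\eta_k\phi\in H^1_0(\Omega)$, and \eqref{phibound} gives
\begin{equation}\label{null}
Q_u(\eta_k\phi)-\mu_\infty\int\eta_k^2\phi^2\,dx=\int\phi^2|\nabla\eta_k|^2\,dx\leq\frac Ck .
\end{equation}
Letting $k\to\infty$, we obtain $\mu(u)\leq\mu_\infty$.
\end{proof}

Both propositions apply to the minimal solutions of a fixed smooth domain as $\lambda\uparrow\lambda^*$. Hence {\it every extremal solution in dimension ten is bounded away from a finite set of interior points, at each of which \eqref{asymp} holds.}

\section{Proofs of Theorems \ref{th:round} and \ref{th:crit}}\label{sec:proof}

\subsection{Continuity and persistence}

We prove (i) and (ii) of Theorem \ref{th:crit}. It is enough to argue along a subsequence of an arbitrary subsequence. Write $u_j^*:=u^*_{\Omega_j}$. By (F4), we may assume that $\lambda^*(\Omega_j)\to\lambda\in(0,\infty)$. Let $u_j$ be the minimal solution on $\Omega_j$ for a parameter $\lambda_j<\lambda^*(\Omega_j)$, chosen so close to $\lambda^*(\Omega_j)$ that:
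\begin{enumerate}[(a)]
\item $\lambda^*(\Omega_j)-\lambda_j\leq1/j$ and $\mu(u_j)-\mu(\Omega_j)\leq1/j$;
\item $u_j^*-u_j\leq1/j$ at all points whose distance to the singular set of $u_j^*$ is at least $1/j$;
\item $e^{U_j(z)}\geq j$ at each singular point $z$ of $u_j^*$, and $e^{U_j(z)}\geq j|z-z'|^{-2}$ for any other singular point $z'$.
\end{enumerate}
Let $u$ and $\Sigma$ be as in Section \ref{sec:blow}. By (c) and Proposition \ref{prop:blow}, the singular points of $u_j^*$ accumulate only on $\Sigma$. By (c) and the bound $e^{U_j}\leq C|x-y_j|^{-2}$, two of them cannot converge to the same point. Hence
\begin{equation}\label{count}
u_j^*\hbox{ has at most }\#\Sigma\hbox{ singular points for $j$ large.}
\end{equation}
By (a) and Proposition \ref{prop:eig}, $\mu(\Omega_j)\to\mu(u)$.

We claim that $u=u^*_\Omega$. If $u$ is unbounded, this is (F1). If $u$ is bounded, then $\Sigma=\emptyset$ and $u_j^*$ is bounded for $j$ large. By (F2), $\mu(\Omega_j)=0$, so $\mu(u)=0$, and (F1) and (F2) give $\lambda=\lambda^*(\Omega)$. This proves the claim, and (i) follows. We note for later use that, by (b),
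\begin{equation}\label{convstar}
\begin{array}{l}
(u_j^*)\hbox{ is uniformly bounded outside any neighborhood of }\Sigma\hbox{ for $j$ large,}\\
\hbox{and }u_j^*\to u^*_\Omega\hbox{ locally uniformly in }\Omega\setminus\Sigma .
\end{array}
\end{equation}
If $\mu(\Omega)>0$, then $\mu(\Omega_j)>0$ for $j$ large, and $u_j^*$ is unbounded by (F2). This is (ii).

\medskip
\noindent{\it Proof of Theorem \ref{th:round}.} If the theorem fails, a translation and a dilation give a sequence of counterexamples with $\Omega_j\to B_1$. By (F3) and parts (i) and (ii) of Theorem \ref{th:crit}, $u^*_{\Omega_j}$ has exactly one singular point for $j$ large. The expansion \eqref{asymp} was obtained in Section \ref{sec:blow}.\qed

\subsection{The degenerate case}

\begin{lemma}\label{lem:critical}
Let $\Omega$ be a smooth bounded domain such that $u=u^*_\Omega$ is unbounded and $\mu(\Omega)=0$. Let $\Sigma$ be the singular set, and let $\phi$ be as in \eqref{ground}.
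\begin{enumerate}[i)]
\item We have $\phi>0$ in $\Omega\setminus\Sigma$, $\partial_\nu\phi<0$ on $\partial\Omega$, and $\phi\geq c|x-y|^{-4}$ near each $y\in\Sigma$.
\item Every positive solution of $-\Delta\xi=e^U\xi$ in $\Omega\setminus\Sigma$ is a multiple of $\phi$.
\item If $U$ extends smoothly across $\partial\Omega$, then the form $\int|\nabla f|^2-e^Uf^2$ takes negative values on every open neighborhood of $\overline\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions of (i) are the maximum principle and Hopf's lemma. Near $y\in\Sigma$, the function $\psi=e^{4t}\phi$ satisfies $|\bar\psi''|\leq Ce^{t/3}\bar\psi$. By (A3), $\bar\psi$ is bounded away from zero as $t\to-\infty$, and Harnack's inequality gives the third assertion.

By \eqref{null}, $Q_u(\eta_k\phi)\to0$. For $\xi$ as in (ii), Picone's inequality reads
$$Q_u(\eta_k\phi)\geq\int\xi^2\left|\nabla(\eta_k\phi/\xi)\right|^2dx.$$
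So $\phi/\xi$ is constant.

Suppose that the form in (iii) is nonnegative on a neighborhood of $\overline\Omega$, and let $f$ be a test function supported near a point of $\partial\Omega$. By the Cauchy--Schwarz inequality, the associated bilinear form tends to zero on the pair $(\eta_k\phi,f)$. Its value for $k$ large is $\int_{\partial\Omega}f\,\partial_\nu\phi\,d\sigma$. This contradicts (i).
\end{proof}

We shall also need a comparison principle. Let $U_1,U_2\in H^1(B)$ solve $-\Delta U_i=e^{U_i}\in L^2(B)$ in a ball $B$, and assume that $U_1$ is stable in $B$. Then
\begin{equation}\label{comp}
U_1\leq U_2\hbox{ on }\partial B\quad\Longrightarrow\quad U_1\leq U_2\hbox{ in }B .
\end{equation}
Indeed, if $f:=(U_1-U_2)_+$ were not zero, the strict convexity of the exponential would give $\int|\nabla f|^2=\int(e^{U_1}-e^{U_2})f<\int e^{U_1}f^2$.

\medskip
\noindent{\it Proof of Theorem \ref{th:crit}(iv).} Let $u=u^*_\Omega$. By Hopf's lemma and interior analyticity, the sets $\{u>s\}$ are analytic domains for small $s>0$, and they converge smoothly to $\Omega$. On each of them, $u-s$ is an unbounded stable solution with parameter $\lambda^*e^s$. It is thus the extremal solution, by (F1). As $u$ is stable in $\Omega$, Lemma \ref{lem:critical}(iii) shows that $\mu(\{u>s\})>0$.\qed

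\medskip
\noindent{\it Proof of Theorem \ref{th:crit}(iii).} We may assume that $u=u^*_\Omega$ is unbounded. Since $\partial\Omega$ is analytic, $u$ extends analytically across it \cite{Mo}, and the extension solves the same equation. For small $s>0$, let $\Omega_s\supset\overline\Omega$ be the analytic domain bounded by the level set $\{u=-s\}$. These domains converge smoothly to $\Omega$ as $s\to0$. Put
$$U:=u+\log\lambda^*(\Omega),\qquad U_s:=u^*_{\Omega_s}+\log\lambda^*(\Omega_s),\qquad d_s:=U-U_s .$$
The function $u+s$ solves \eqref{G} on $\Omega_s$ with parameter $\lambda^*(\Omega)e^{-s}$. By (F1), $d_s$ is therefore a nonpositive constant on $\partial\Omega_s$. We assume that $U_s$ is unbounded along a sequence $s\to0$, and we derive a contradiction.

\smallskip
{\bf Step 1: Normalization.} Fix $\rho>0$ such that the closed balls of radius $2\rho$ centered on $\Sigma$ are disjoint and lie in $\Omega$. Let $\Sigma_\rho$ be the union of the balls $B_\rho(y)$, $y\in\Sigma$, and set
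$$N_s:=\sup_{\Omega_s\setminus\Sigma_\rho}|d_s| .$$
This number is finite for $s$ small, by \eqref{convstar}. If $N_s=0$, then $U=U_s$ by \eqref{comp}. This is excluded, because $U$ is unstable in $\Omega_s$ by Lemma \ref{lem:critical}(iii). So $N_s>0$.

\smallskip
{\bf Step 2: An upper bound.} Fix $A>0$ such that $A\phi\geq1$ in $\Sigma_{2\rho}$. We claim that $d_s\leq AN_s\phi$ in $\Sigma_{2\rho}$. This is clear outside $\Sigma_\rho$. Since $U_s$ is bounded from below, Lemma \ref{lem:critical}(i) shows that $f:=(d_s-AN_s\phi)_+$ vanishes near $\Sigma$. Hence $f\in H^1_0(\Sigma_\rho)$. On the set where $f>0$, we have
$$-\Delta(d_s-AN_s\phi)=e^U\left(1-e^{-d_s}-AN_s\phi\right)<e^Uf .$$
Testing with $f$ and using the stability of $u$, we get $f=0$. The claim is proved.

\smallskip
{\bf Step 3: The limit of $d_s/N_s$.} We have $-\Delta d_s=V_sd_s$, where $V_s$ lies between $e^U$ and $e^{U_s}$. By \eqref{convstar}, $V_s$ is uniformly bounded away from $\Sigma$ and converges locally uniformly to $e^U$. The nonnegative function $\xi_s:=A\phi-d_s/N_s$ satisfies
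$$-\Delta\xi_s=V_s\xi_s+A(e^U-V_s)\phi\quad\hbox{in }\Sigma_{2\rho}\setminus\Sigma,$$
and it is bounded outside $\Sigma_\rho$. By Harnack's inequality, it is locally bounded in $\Sigma_{2\rho}\setminus\Sigma$.

By interior and boundary elliptic estimates, a subsequence of $d_s/N_s$ therefore converges to a solution $w$ of $-\Delta w=e^Uw$ in $\Omega\setminus\Sigma$. This solution is $C^1$ up to $\partial\Omega$, and satisfies
$$\sup_{\Omega\setminus\Sigma_\rho}|w|=1,\qquad w\leq0\hbox{ on }\partial\Omega,\qquad w\leq A\phi\hbox{ near }\Sigma .$$
As $\partial_\nu\phi<0$, the function $A'\phi-w$ is positive in $\Omega\setminus\Sigma$ for $A'$ large. By Lemma \ref{lem:critical}(ii), $w=c\phi$ for some $c\neq0$.

\smallskip
{\bf Step 4: Conclusion.} For $s$ small along the subsequence, $d_s$ has a strict constant sign on $\partial\Sigma_\rho$. Both $U$ and $U_s$ are stable in $\Sigma_\rho$, so they are ordered there, by \eqref{comp}. Some ball $B=B_\rho(y)$ with $y\in\Sigma$ contains a singular point of $U_s$. If $U_s\leq U$ in $B$, this point must be $y$. If $U_s\geq U$ in $B$, then $y$ is again a singular point of $U_s$. In both cases, \eqref{asymp} shows that $d_s(x)\to0$ as $x\to y$.

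On the other hand, $|d_s|\in H^1(B)$ satisfies $-\Delta|d_s|=|e^U-e^{U_s}|\geq0$. Hence $|d_s|\geq\min_{\partial B}|d_s|>0$ in $B$. This contradiction ends the proof of Theorem \ref{th:crit}.\qed

\section{Convex domains: proof of Theorem \ref{th:convex}}\label{sec:convex}

\subsection{Eccentric domains}

Suppose that (i) fails. There are then smooth convex domains $\Omega_j$, of inradius one and of diameter tending to infinity, whose extremal solutions are singular at the origin. Their widths are bounded, so by (F4) we may assume that $\lambda^*(\Omega_j)\to\lambda\in(0,\infty)$. Choose minimal solutions $u_j$ on $\Omega_j$ with $\lambda_j\to\lambda$ and $u_j(0)\to\infty$.

\smallskip
{\bf Step 1: The limit.} Along a subsequence, $\overline{\Omega}_j$ converges locally in the Hausdorff sense to an unbounded closed convex set. Let $D$ be its interior. By Lemma \ref{lem:L3}, $u_j\to u$ weakly in $H^1_{loc}(\R^{10})$, and
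\begin{equation}\label{uloc}
\sup_{y\in\R^{10}}\int_{B_1(y)}\left(e^{3u}+|\nabla u|^2\right)dx<\infty .
\end{equation}
The function $u\geq0$ vanishes a.e.\ outside $D$ and is a stable solution of $-\Delta u=\lambda e^u$ in $D$. It is unbounded, by Lemma \ref{lem:eps} and because $u_j(0)\to\infty$. In particular, $D\neq\emptyset$.

An unbounded open convex set $D$ contains a half-line, say of direction $e$, and $D+\R e$ is the increasing union of the sets $D-te$. We repeat this operation as long as the cross-section is unbounded. After a rotation, we obtain a cylinder
$$\hat D=\R^m\times\omega\supset D,$$
where $\omega$ is a bounded open convex set, and every compact subset of $\hat D$ has a translate contained in $D$. Since the inradius of $D$ is at most one, $1\leq m\leq9$. We write $x=(s,z)\in\R^m\times\R^{10-m}$.

\smallskip
{\bf Step 2: A bounded solution on the cross-section.} Let $\omega'\Subset\omega$ be a smooth domain. Let $\zeta_R=R^{-m}\zeta(\cdot/R)$, where $\zeta\in C_c^\infty(\R^m)$ is a probability density. Average $u$ in the variable $s$ against $\zeta_R$, on a translate of $\operatorname{supp}\zeta_R\times\overline{\omega'}$ that lies in $D$. By \eqref{uloc} and Jensen's inequality, the averages $u_R\geq0$ are bounded in $H^1(\omega')$ and satisfy
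$$-\Delta u_R\geq\lambda e^{u_R}-g_R,\qquad\|g_R\|_{L^2(\omega')}\leq CR^{-2}.$$
As $R\to\infty$, we get a nonnegative supersolution on $\omega'$. Since $\omega'$ is arbitrary, (F1) gives $\lambda\leq\lambda^*(\omega')$ for all smooth domains $\omega'\Subset\omega$.

By \cite{CR}, the exponentials of the corresponding minimal solutions are bounded in $L^q$ for each $q<5$, in terms of $|\omega|$ only. As $\dim\omega\leq9$, these solutions are uniformly bounded. When $\omega'$ increases to $\omega$, they converge to a bounded stable solution $\hat u\in H^1_0(\omega)$ with parameter $\lambda$. We put $V:=\lambda e^{\hat u}$. Let $\xi>0$ be the first Dirichlet eigenfunction of $-\Delta-V$ on $\omega$, and let $\hat\mu\geq0$ be its eigenvalue.

\smallskip
{\bf Step 3: We claim that $u\leq\hat u$.} This will contradict Step 1. The argument adapts the integral estimates of \cite{CR,F} to the difference of the two solutions. On $\hat D$, define
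$$d:=(u-\hat u)_+,\qquad g:=d/\xi,\qquad T:=\min\{g,1\},\qquad f:=gT,\qquad\eta:=e^{-|s|/R}.$$
By \eqref{uloc}, the functions $dT\eta$ and $dT^2\eta^2$ belong to $H^1_0(D)$. The bilinear form $\hat Q$ of $-\Delta-V$ on $\hat D$ satisfies
$$\hat Q(\xi f_1,\xi f_2)=\int\xi^2\left(\nabla f_1\cdot\nabla f_2+\hat\mu f_1f_2\right).$$
Set
$$X:=\int\xi^2\left(|\nabla f|^2+\hat\mu f^2\right)\eta^2,\qquad Z:=\int\xi^2f^2\eta^2,\qquad I:=\int V(e^d-1)d^2T^2\eta^2 .$$
The stability of $u$, tested with $dT\eta=\xi f\eta$, gives
\begin{equation}\label{c1}
I\leq\hat Q(\xi f\eta,\xi f\eta)\leq\left(\sqrt X+\sqrt Z/R\right)^2 .
\end{equation}
Next, we test the equation of $u-\hat u$ with $dT^2\eta^2$. We use the elementary inequalities
$$e^d-1-d\leq\tfrac12d(e^d-1),\qquad\nabla g\cdot\nabla(gT^2)\geq\tfrac34|\nabla f|^2,\qquad gT^2|\nabla g|\leq f|\nabla f|,$$
and we find
\begin{equation}\label{c2}
\frac34X-\frac2R\sqrt{XZ}\leq\hat Q(d,dT^2\eta^2)=\int V(e^d-1-d)\,dT^2\eta^2\leq\frac I2 .
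\end{equation}
Together, \eqref{c1} and \eqref{c2} give $X+I\leq CR^{-2}Z$.

Fix a nonempty open set $\omega'\Subset\omega$ and put $D':=\R^m\times\omega'$. Since the first eigenvalue on $\omega$ is simple and isolated, we have $Z\leq CX+C\int_{D'}f^2\eta^2$. Also, $I\geq c\int_{D'}gf^2\eta^2$. For $R$ large, we conclude that
$$\int_{D'}gf^2\eta^2\leq C_1R^{-2}\int_{D'}f^2\eta^2 .$$
The contribution of the set $\{g>2C_1R^{-2}\}$ to the right-hand side is absorbed by the left-hand side. On the complement of this set, $f^2\leq g^4\leq CR^{-8}$. Therefore
$$\int_{D'}gf^2\eta^2\leq CR^{m-10}.$$
Since $m\leq9$, letting $R\to\infty$ gives $g=0$ in $D'$. As $\omega'$ is arbitrary, the claim follows. This proves (i).

\subsection{The number of singular points}

Suppose that (ii) fails along a sequence $\Omega_j$ of inradius one. By (i) and Blaschke's selection theorem, after translations and along a subsequence, $\Omega_j\to\Omega$ for some bounded open convex set $\Omega$. Section \ref{sec:blow} applies to Lipschitz sets, and so does the proof of \eqref{count}. The number of singular points of $u^*_{\Omega_j}$ is thus bounded, which is a contradiction. Theorem \ref{th:convex} is proved.\qed

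\subsection{Proof of Corollary \ref{cor}}

(i) For $a\geq1$, let $E_a:=\{a^{-2}x_1^2+x_2^2+\dots+x_{10}^2<1\}$. The function $a\mapsto\mu(E_a)$ is continuous by Theorem \ref{th:crit}(i). It is positive at $a=1$ by (F3), and zero for $a$ large by Theorem \ref{th:convex} and (F2). Let $a_*>1$ be its first zero. The extremal solution is unbounded for $a<a_*$ by (F2), and hence also for $a=a_*$ by Theorem \ref{th:crit}(i). The last assertion is Theorem \ref{th:crit}(iii).

(ii) For $k=1$, take a ball. For $k\geq2$, let $\Omega$ be the union of $k$ unit balls, far from each other, which are permuted cyclically by a rotation. Join them to the origin by thinner and thinner tubes, so as to obtain smooth domains $\Omega_j\to\Omega$ that are diffeomorphic to a ball and invariant under this rotation.

Section \ref{sec:blow} does not require $\Omega$ to be connected. By (F1), a stable solution on $\Omega$ has the same restriction to each ball. The proof of Theorem \ref{th:crit}(i) and (ii) therefore applies without change. For $j$ large, $u^*_{\Omega_j}$ has at least one and at most $k$ singular points, all close to centers of the balls. By symmetry, it has exactly $k$.\qed

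\section*{Appendix: Equations on cylinders}

\noindent{\bf (A1)} {\it There are $\eps_1\in(0,1]$ and $C>0$ such that, if $v$ solves \eqref{eq:v} and $|v|\leq\eps_1$ on $(t_1,t_2)\times\Sp$, where $-\infty\leq t_1<t_2\leq+\infty$, then}
$$|v|\leq C\left(e^{-(t-t_1)/3}+e^{-(t_2-t)/3}\right).$$

This is the usual three-cylinder argument. None of the exponents \eqref{roots} lies in $[-\frac25,\frac25]$. By separation of variables, a solution of the linear homogeneous equation that is bounded by $1$ on $\{|t|<L\}$ is therefore bounded by $Ce^{-2L/5}$ on $\{t=0\}$. Fix $L$ so that this bound is less than $e^{-L/3}$. By compactness, if $\eps_1$ is small, then
$$\sup_{t=t_0}|v|\leq e^{-L/3}\sup_{|t-t_0|<L}|v|\quad\hbox{for }t_1+L\leq t_0\leq t_2-L .$$
Iterating this inequality gives (A1).

\medskip
\noindent{\bf (A2)} {\it Let $P$ be either the operator on the left-hand side of \eqref{eq:v} or $\partial_t^2+\Delta_{\Sp}$. Assume that $v=O(e^{-\beta t})$ and $Pv=O(e^{-\gamma t})$ as $t\to+\infty$, and let $\beta<\gamma'<\gamma$. Then, up to a remainder that is $O(e^{-\gamma't})$ in $C^1$, the function $v$ is a finite sum of separated solutions of $Pv=0$ whose exponents lie in $[-\gamma',-\beta]$.}

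This follows from the expansion in spherical harmonics, the variation of constants formula and local elliptic estimates. The exponents are given by \eqref{roots} for the first operator, and are $\pm\sqrt{\ell(\ell+8)}$ for the second.

\medskip
\noindent{\bf (A3)} {\it Let $f>0$ satisfy $|f''|\leq Ce^{-ct}f$ for $t\geq0$, where $c>0$. Then $f=c_1t+c_2+o(1)$ and $f'\to c_1$ as $t\to+\infty$, with $(c_1,c_2)\neq(0,0)$.}

Indeed, $f''=qf$ with $q=O(e^{-ct})$. Solving the associated Volterra equation from $+\infty$ gives a basis of solutions of the form $1+o(1)$ and $t+o(1)$, with derivatives $o(1)$ and $1+o(1)$. The statement at $-\infty$ follows by reflection.

\end{document}
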